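\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{corol}[teor]{Corollary}
\newtheorem{lemma}[teor]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\JJ}{\mathcal{J}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\av}{av}

\begin{document}

\title[Symplectic uniformization]{Symplectic uniformization of
positively curved K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,\omega)$ be a complete K\"ahler manifold with nonnegative
holomorphic bisectional curvature. In Theorem \ref{main} we prove that
the symplectic type of $\omega$ depends only on the complex structure
and on the cohomology class. In particular, every such form on $\C^n$
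is symplectomorphic to the flat one. We also show that a complete
noncompact K\"ahler manifold with positive sectional curvature is
equivariantly symplectomorphic to the standard $\R^{2n}$. Combined with
the recently announced solution of Yau's uniformization conjecture, the
theorem gives global Darboux coordinates on every complete noncompact
K\"ahler manifold with positive bisectional curvature. The main step is
the construction of a plurisubharmonic exhaustion with bounded
gradient, with no assumption on volume growth and no upper bound on the
curvature.
\end{abstract}

\subjclass[2020]{53D05, 53C55, 32U10}
\maketitle

\section{Introduction}

A theorem of McDuff \cite{mc} says that a complete, simply connected
K\"ahler manifold $(M,\omega)$ with nonpositive sectional curvature has
global Darboux coordinates: there is a diffeomorphism
$\Psi:M\to\R^{2n}=\C^n$ with $\Psi^*\omega_0=\omega$, where
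$\omega_0=\sum dx_j\wedge dy_j$. This is much more than a statement on
the diffeomorphism type, since $\R^{2n}$ carries exotic symplectic
forms for $n\geq2$ \cite{gr}. For Hermitian symmetric spaces of
noncompact type, Di Scala and Loi \cite{dl} found an explicit $\Psi$,
which commutes with the isotropy group and ties the space to its
nonnegatively curved dual. Recently Cristofaro-Gardiner \cite{cg}
extended McDuff's theorem to almost K\"ahler manifolds.

\medskip

\noindent The subject of this paper is the global Darboux problem for
the opposite sign of the curvature. The natural setting is that of
Yau's uniformization conjecture, where only the holomorphic bisectional
curvature is assumed to have a sign. We prove the following.

\begin{teor}\label{main}
Let $(M,\omega)$ be a connected complete K\"ahler manifold of complex
dimension $n$ with nonnegative holomorphic bisectional curvature. Then:
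\begin{itemize}
\item[(E)] $M$ has a smooth plurisubharmonic {\em exhaustion} with
bounded gradient. It can be chosen strictly plurisubharmonic if $M$ is
noncompact and the bisectional curvature is positive at one point;

\item[(S)] $\omega$ is {\em stable}: if $\omega'$ is a complete
K\"ahler form on the same complex manifold, with nonnegative
bisectional curvature and cohomologous to $\omega$, then
$\Psi^*\omega'=\omega$ for a diffeomorphism $\Psi$ of $M$ isotopic to
the identity;

\item[(D)] if $M$ is biholomorphic to $\C^n$, then it has global
{\em Darboux coordinates}, that is, there is a diffeomorphism $\Psi$ of
$M$ onto $\C^n$ with $\Psi^*\omega_0=\omega$;

\item[(I)] if $M$ is noncompact with positive sectional curvature, then
such a $\Psi$ exists with no hypothesis on the complex structure, and
it can be chosen to {\em intertwine} the group of holomorphic
isometries of $M$ with a subgroup of $U(n)$.
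\end{itemize}
\end{teor}

Liu \cite{liu} proved that the hypothesis of (D) holds if $M$ has
maximal volume growth. The main theorem of the preprint \cite{oa} is
Yau's conjecture: the hypothesis of (D) holds if $M$ is noncompact and
the bisectional curvature is positive. Hence we get the symplectic
uniformization of these manifolds.

\begin{corol}\label{unif}
A connected complete noncompact K\"ahler manifold is symplectomorphic
to $(\R^{2n},\omega_0)$ if it has
\begin{itemize}
\item[(a)] positive holomorphic bisectional curvature, or
\item[(b)] nonnegative holomorphic bisectional curvature and maximal
volume growth.
\end{itemize}
\end{corol}

Case (a) is the only statement in this paper that depends on \cite{oa}.
The proof of Theorem \ref{main} uses published results only.

\medskip

\noindent A biholomorphism with $\C^n$ does not by itself determine the
symplectic type of a complete metric, since $\C$ already has complete
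metrics of finite area. The closest earlier results that we know in
nonnegative curvature concern Ricci solitons. Loi and Zedda \cite{lz},
who asked for positively curved manifolds with global Darboux
coordinates, constructed such coordinates on explicit solitons. Cao and
Hamilton \cite{ch} embedded the compact subsets of certain steady
solitons symplectically in $\C^n$.

Property (S) also singles out the symmetric spaces. If $M^*$ is a
Hermitian symmetric space of compact type, each of its K\"ahler classes
contains an invariant form. So every complete K\"ahler form with
nonnegative bisectional curvature on $M^*\times\C^m$ is
symplectomorphic to a symmetric one. By (I), fixed point sets of
holomorphic isometries are mapped onto complex linear subspaces, which
is a partial analogue of Ciriza's theorem \cite{ci}.

\medskip

\noindent Most of the work lies in (E). Under positive sectional
curvature it is due to Greene and Wu \cite{gw}. Ni and Tam \cite{nt}
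obtained it when the Busemann function is proper. Under positive
bisectional curvature it appears as an additional hypothesis, called
strong Steinness, in \cite{dps2} and \cite{jwu}. Note that (E) contains
a proof, independent of \cite{oa} and of the Ricci flow, that the
manifolds of Yau's conjecture are Stein.

Our starting point is an idea of Datar, Pingali and Seshadri
\cite{dps1,dps2,dps3}, also developed by Yin \cite{yin}: one studies
holomorphic objects that are square integrable with respect to a
Lipschitz plurisubharmonic weight of finite Monge--Amp\`ere mass. Those
authors obtain the weight by solving nonlinear equations, and use it to
bound the integral of the top power of the Ricci form. We obtain a
weight from an obstacle problem and prove that it is {\em proper}. The
new observation is that, for large times, the heat flow flattens a
plurisubharmonic function on compact sets while retaining its decay at
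infinity. Since the weighted spaces of holomorphic functions are finite
dimensional, this forces a lower bound for the volume of balls along
each sublevel set of the weight, in a weighted measure of finite total
mass.

\medskip

\noindent Section \ref{secpre} gathers the analytic tools. In Section
\ref{secmoser} we prove a Moser theorem for noncompact K\"ahler
manifolds, which reduces (S) and (D) to (E). Section \ref{secirr}
proves (E) for irreducible manifolds. The general case and (I) are
treated in Section \ref{secgen}. Two integral inequalities are deferred
to an appendix.

\section{Plurisubharmonic functions and nonnegative bisectional
curvature}\label{secpre}

\subsection{Notation and pluripotential theory}
Manifolds are connected. We write $\omega(X,Y)=g(JX,Y)$ and
$d^cu=-du\circ J$, so that
\[
dd^cu(X,JX)=\Hess u(X,X)+\Hess u(JX,JX),\qquad
\iota_{\nabla u}\omega=d^cu .
\]
For $a\geq0$ one has $a\,du\wedge d^cu\leq\omega$ if and only if
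$a|\nabla u|^2\leq1$. An exhaustion is a function with compact sublevel
sets. Plurisubharmonic (psh) functions are not identically $-\infty$.
An upper semicontinuous function $u\not\equiv-\infty$ is psh if and
only if every $C^2$ function $q$ touching $u$ from above satisfies
$dd^cq\geq0$ at the point of contact.

We use the Bedford--Taylor theory \cite{bt} for continuous functions
that are locally sums of psh and smooth functions. The products
$dd^cu_1\wedge\dots\wedge dd^cu_k$ of continuous psh functions are
closed positive currents, and they are continuous under locally uniform
convergence. One may integrate by parts when one of the two functions
involved has compact support. If a continuous function $h$ has a psh
minorant, it has a largest one, denoted by $\widehat h$. When
$\widehat h$ is continuous, $(dd^c\widehat h)^n=0$ on
$\{\widehat h<h\}$.

In the rest of this section $M$ is complete and noncompact, with
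nonnegative bisectional curvature, and hence with nonnegative Ricci
curvature. We fix $p\in M$ and put $r=d(p,\cdot)$. The balls $B(x,R)$
are closed, functions are integrated against the Riemannian volume, and
$\av_B$ is the average over $B$.

\subsection{Elliptic and parabolic estimates}
We use the volume doubling property. We also use the mean value
inequality of Li and Schoen and the gradient estimate of Cheng and Yau
(see \cite{li}), which for a holomorphic function $f$ give
\begin{equation}\label{mv}
\max_{B(x,2)}\left(|f|^2+|df|^2\right)\leq C(n)\av_{B(x,4)}|f|^2 .
\end{equation}
Let $H_t$ be the heat kernel, which has total mass one, and put
$P_tu=\int H_t(\cdot,y)u(y)\,dy$. If $u$ is $L$-Lipschitz, then so is
$P_tu$, and the inequality $\Delta d(x,\cdot)^2\leq4n$ gives
\begin{equation}\label{close}
|P_tu-u|\leq2L\sqrt{nt}.
\end{equation}
By Li and Yau \cite{ly}, a nonnegative solution $U$ of the heat
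equation on $M\times(0,\infty)$ satisfies
\begin{gather}
|\nabla U|^2\leq U\,\partial_tU+nU^2/t,\label{liyau}\\
U(x,t)\leq(s/t)^n\,e^{d(x,y)^2/4(s-t)}\,U(y,s)\qquad(t<s),\label{harnack}
\end{gather}
and there is $c_0=c_0(n)>0$ such that
\begin{equation}\label{lower}
H_t(y,y')\geq\frac{c_0}{\Vol B(x,\sqrt t)}
\qquad\text{for }y,y'\in B(x,\sqrt t).
\end{equation}

\begin{teor}[Ni--Tam {\cite[Theorems 3.1 and 3.2]{nt}}]\label{nitam}
Let $u$ be continuous and psh, with $|u|\leq C(1+r)$. Then $P_tu$ is
smooth and psh for all $t>0$, and for small $t$ the kernel of
$dd^cP_tu$ is a parallel subbundle of $TM$. If $u$ is bounded, it is
constant.
\end{teor}

In \cite{nt} plurisubharmonicity is stated on a time interval that
depends only on the growth rate of $u$. The semigroup property extends
it to all $t$.

Finally we need the H\"ormander--Demailly estimate
\cite[Th\'eor\`eme 5.1]{de}, applied to the anticanonical bundle, which
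is semipositive. Let $\Theta$ be psh with $dd^c\Theta\geq\theta$, where
$\theta$ is a smooth positive $(1,1)$-form, and let $\alpha$ be a
$\bar\partial$-closed $(0,1)$-form. If the integral on the right below
is finite, there is a function $v$ with
\begin{equation}\label{horm}
\bar\partial v=\alpha,\qquad
\int_M|v|^2e^{-\Theta}\leq C(n)\int_M|\alpha|_\theta^2\,e^{-\Theta}.
\end{equation}

\subsection{Lipschitz envelopes}
The next lemma is a curved version of Walsh's translation argument
\cite{wa}. The second variation computation in it is the usual one for
this curvature condition, as in \cite{gw2,wu}.

\begin{lemma}\label{env}
{\rm (i)} For every $x$ one has $dd^cd(x,\cdot)^2\leq4\omega$ in the
sense of currents.

{\rm (ii)} Let $w$ be psh with $w\leq kr+C$, and let $L>k\geq0$. Then
\[
Q_Lw(x)=\max_{y\in M}\big(w(y)-L\,d(x,y)\big)
\]
is an $L$-Lipschitz psh function, and $Q_Lw\geq w$.

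{\rm (iii)} If $h$ is $1$-Lipschitz and has a psh minorant, then
$\widehat h$ is $1$-Lipschitz.
\end{lemma}

\begin{proof}
Let $\gamma:[0,1]\to M$ be a minimizing geodesic from $x_0$ to $y_0$,
and let $T_s$ be the parallel transport along it. For
$V=(a,b)\in T_{x_0}M\times T_{y_0}M$ put
$\xi(s)=T_s((1-s)a+sT_1^{-1}b)$, and for small $V$ define
\[
E(\exp a,\exp b)=\int_0^1\Big|\frac{d}{ds}\exp_{\gamma(s)}\xi(s)\Big|^2ds .
\]
The function $E$ is smooth and touches $d^2$ from above at $(x_0,y_0)$.
By the second variation formula,
\[
\Hess E(V,V)=2\int_0^1\big(|\xi'|^2-R(\xi,\gamma',\gamma',\xi)\big)\,ds .
\]
The vector $JV$ corresponds to $J\xi$, and the curvature terms of $\xi$
and $J\xi$ add up to a bisectional curvature. Hence
\begin{equation}\label{second}
dd^cE(V,JV)\leq4|b-T_1a|^2 .
\end{equation}
Taking $a=0$ and using test functions, we get (i).

In (ii) only plurisubharmonicity needs a proof. Let $q$ touch $Q_Lw$
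from above at $x_0$, and let $y_0$ realize the maximum. If $y_0=x_0$,
then $q$ touches $w$ from above, and so $dd^cq\geq0$ at $x_0$.
Otherwise $q(x)+L\sqrt{E(x,y)}$ touches the psh function
$(x,y)\mapsto w(y)$ from above at $(x_0,y_0)$. We evaluate its Levi
form on $(a,T_1a)$. Since $dd^c\sqrt E\leq dd^cE/(2\sqrt E)$,
inequality (\ref{second}) gives $dd^cq(a,Ja)\geq0$.

In (iii), for every $L>1$ the function $Q_L\widehat h$ is a psh
minorant of $h$. It therefore equals $\widehat h$.
\end{proof}

\section{A noncompact Moser theorem and the reduction of (S) and (D)
to (E)}\label{secmoser}

No curvature assumption is made in this section. We call $\rho$
{\em admissible} for a K\"ahler form $\omega$ if it is a smooth psh
exhaustion with $\rho\geq0$ and $d\rho\wedge d^c\rho\leq\omega$. A
function as in (E) becomes admissible after scaling and adding a
constant.

\begin{teor}\label{moser}
Let $\omega$ and $\omega'$ be cohomologous K\"ahler forms on a complex
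manifold $M$, each having an admissible function. Then
$\Psi^*\omega'=\omega$ for a diffeomorphism $\Psi$ isotopic to the
identity. If a compact Lie group $G$ acts holomorphically and preserves
both forms, $\Psi$ can be chosen to commute with $G$.
\end{teor}

This is modelled on the theorem of Eliashberg and Gromov
\cite{eg} (see also \cite{ce}) on forms $dd^c\psi$, where $\psi$ is a
strictly psh exhaustion with complete gradient field, and the use of
convex reparametrizations comes from there. Here the forms need not
have potentials.

\begin{proof}
Write $\omega\sim\omega'$ if the conclusion holds. By averaging, the
admissible functions and the primitive $\lambda$ below can be taken
$G$-invariant, and then all the flows commute with $G$.

{\em Step 1. If $\rho$ is admissible for $\omega$ and $h$ is smooth
with $h',h''\geq0$, then $\omega\sim\omega+dd^ch(\rho)$.}
For $0\leq t\leq1$ the K\"ahler form $\sigma_t=\omega+t\,dd^ch(\rho)$
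satisfies
\[
\sigma_t\geq(1+th''(\rho))\,d\rho\wedge d^c\rho .
\]
Let $X_t$ be minus the gradient of $h(\rho)$ for the metric of
$\sigma_t$. Then $\dot\sigma_t+d\iota_{X_t}\sigma_t=0$. Along an
integral curve $x(t)$ of $X_t$, the function $y(t)=\rho(x(t))$
satisfies
\[
-\frac{h'(y)}{1+th''(y)}\leq\dot y\leq0 .
\]
Thus $y$ is nonincreasing, while $y+th'(y)$ is nondecreasing. For
$s\leq t$ we obtain
\[
y(t)\leq y(s)\leq y(t)+h'(y(t)).
\]
So integral curves stay in compact sets in both time directions. The
flow therefore consists of diffeomorphisms $\Psi_t$ of $M$,
$0\leq t\leq1$, and $\Psi_t^*\sigma_t=\omega$.

{\em Step 2. If one function $\rho$ is admissible for both forms, then
$\omega\sim\omega'$.}
Write $\omega'=\omega+d\lambda$. Since $\rho$ is proper, we can choose
$h$ with $h'\geq0$ and
\[
h''(\rho)>\max_{0\leq t\leq1}|\lambda|^2_{\omega+td\lambda}
\quad\text{on }M .
\]
Put $\Omega_t=\omega+t\,d\lambda+dd^ch(\rho)$ and define $Y_t$ by
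$\iota_{Y_t}\Omega_t=-\lambda$. Then
\[
h''(\rho)\,d\rho(Y_t)^2\leq|Y_t|^2_{\Omega_t}=|\lambda|^2_{\Omega_t}
\leq|\lambda|^2_{\omega+td\lambda}<h''(\rho).
\]
Hence $|d\rho(Y_t)|\leq1$, and the flow of $Y_t$ gives
$\Omega_0\sim\Omega_1$. By Step 1, $\omega\sim\Omega_0$ and
$\omega'\sim\Omega_1$.

{\em Step 3.} In general, let $\rho$ and $\rho'$ be admissible for
$\omega$ and $\omega'$. Both are admissible for
\[
\omega''=\omega+\tfrac12dd^c(\rho'^2)\geq\omega+d\rho'\wedge d^c\rho' .
\]
By Step 2, $\omega\sim\omega''\sim\omega'$.
\end{proof}

Theorem \ref{moser} shows that (E) implies (S). Property (D) is the
case $\omega'=\omega_0$ of (S), because $H^2(\C^n,\R)=0$.

\section{The proof of (E) for irreducible manifolds}\label{secirr}

In this section $M$ is complete, noncompact and simply connected, with
nonnegative bisectional curvature, and its holonomy group acts
irreducibly on the real tangent space. In particular $M$ is not flat.

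\begin{lemma}\label{strict}
Every Lipschitz pluriharmonic function on $M$ is constant. If $u$ is a
nonconstant Lipschitz psh function, then $P_tu$ is strictly psh for
small $t>0$.
\end{lemma}

\begin{proof}
If $h$ is pluriharmonic, $\partial h$ is a holomorphic $1$-form, and
$|\partial h|^2$ is psh by the curvature assumption. If $h$ is
Lipschitz, $|\partial h|^2$ is constant by Theorem \ref{nitam}. By
Bochner's formula $\nabla h$ is then parallel, and hence zero.

For small $t$ the kernel of $dd^cP_tu$ is $0$ or $TM$. In the second
case $P_tu$ is constant by the first part. Then $u$ is bounded by
(\ref{close}), and so it is constant.
\end{proof}

\subsection{An extremal function}
Choose holomorphic coordinates $z$ centered at $p$ whose image contains
the closed ball of radius $2$. Put $K=\{|z|\leq1\}$ and
$K'=\{|z|\leq2\}$.

\begin{prop}\label{weight}
There is a nonconstant $1$-Lipschitz psh function $\varphi$ on $M$ with
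$(dd^c\varphi)^n=0$ on $M\setminus K$.
\end{prop}

\begin{proof}
Let $\delta=d(\cdot,K)$, and let
$b=\lim_{s\to\infty}(s-d(\cdot,\gamma(s)))$ be the Busemann function of
a ray $\gamma$ from $p$. It is $1$-Lipschitz and psh \cite{wu}. It is
not constant near $p$, so $\max_{K'}b>\max_Kb$ by the maximum
principle. Fix $\varepsilon>0$ so small that
\[
\varepsilon<\max_{K'}b-\max_Kb,\qquad
\varepsilon\log_2|z|\leq\delta/2\quad\text{on }K'\setminus K .
\]
For $R>\max_{K'}r$ and $0\leq c\leq R$, consider the $1$-Lipschitz
function
\[
h_c=\min\big(\delta,\ |r-R|+c\big).
\]
We have $h_c\geq\delta-R\geq b-\max_Kb-R$. So $\widehat h_c$ exists,
and it is $1$-Lipschitz by Lemma \ref{env}. Clearly
$|\widehat h_c-\widehat h_{c'}|\leq|c-c'|$. By the maximum principle,
\begin{equation}\label{far}
\widehat h_c\leq c<|r-R|+c\quad\text{on }\{r<R\}.
\end{equation}
In particular $\max_{K'}\widehat h_0\leq0$. On the other hand
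$h_R=\delta\geq b-\max_Kb$, so that
$\max_{K'}\widehat h_R>\varepsilon$. We can therefore choose $c$ such
that $\varphi_R=\widehat h_c$ satisfies
$\max_{K'}\varphi_R=\varepsilon$.

Since $\varphi_R\leq0$ on $K$, the maximum principle on the complex
lines through $z=0$ gives
$\varphi_R\leq\varepsilon\log_2|z|\leq\delta/2$ on $K'\setminus K$.
Given $x\notin K$, choose $y\in K'\setminus K$ on a shortest geodesic
from $K$ to $x$. Then
\[
\varphi_R(x)\leq\delta(y)/2+d(y,x)<\delta(x).
\]
Together with (\ref{far}), this shows that $\varphi_R<h_c$ on
$\{r<R\}\setminus K$. Hence $(dd^c\varphi_R)^n=0$ there.

Let $\varphi$ be a locally uniform limit of $\varphi_R$ along a
sequence $R\to\infty$. It is not constant, because $\varphi\leq0$ on
$K$ and $\max_{K'}\varphi=\varepsilon$.
\end{proof}

We fix $\varphi$. By Lemma \ref{strict} and (\ref{close}), we can also
fix a smooth, strictly psh, $1$-Lipschitz function $\psi$ with
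\[
\varphi-C\leq\psi\leq\varphi .
\]
To prove (E) it is enough to show that $\varphi$ is an exhaustion. For
the moment we do not even know that it is bounded below.

\subsection{Weighted spaces of holomorphic functions}
For $k>0$ let $\HH_k$ be the space of holomorphic functions $f$ on $M$
with $\int_M|f|^2e^{-k\varphi}<\infty$. The next result is an
inequality of Bernstein--Walsh type. The integration by parts in its
proof follows the method of \cite{dps1}.

\begin{prop}\label{finite}
Every $f\in\HH_k$ satisfies
$|f|^2e^{-k\varphi}\leq\max_K|f|^2e^{-k\varphi}$ on $M$. Moreover
$\dim\HH_k<\infty$.
\end{prop}

\begin{proof}
Suppose that the inequality fails. After scaling $f$, the function
$w=\frac1k\log|f|^2$ satisfies $w<\varphi$ on $K$ and $w>\varphi$ at
some point. For small $\varepsilon>0$ put
\[
u=\max\big(\varphi,\ (1-\varepsilon)w+\varepsilon\psi\big),\qquad
v=u-\varphi .
\]
Then $u$ is continuous and psh, $0\leq v\leq(w-\varphi)^+$, and $v=0$
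near $K$. The open set $U=\{v>0\}$ is nonempty, and $u$ is smooth and
strictly psh on it.

Let $\{x_i\}$ be a maximal $1$-separated subset of $M$. Put
$V_i=\Vol B(x_i,1)$ and $s_i=\max_{B(x_i,2)}v$. If $s_i>0$, then
(\ref{mv}) and the Lipschitz bound for $\varphi$ give
\[
V_i\,e^{ks_i}\leq C\int_{B(x_i,4)}|f|^2e^{-k\varphi}.
\]
The balls $B(x_i,4)$ have bounded overlap by volume doubling. Hence
\begin{equation}\label{sum}
\sum_iV_i\,s_i(1+s_i)^{n-1}<\infty .
\end{equation}

For $R\geq4$ let $\chi_R=(1-r^2/R^2)^+$. The function $R\chi_R$ is
$2$-Lipschitz, and $\omega+dd^c(R\chi_R)\geq0$ by Lemma \ref{env}(i).
Put
\[
S=\sum_{j=0}^{n-1}(dd^cu)^j\wedge(dd^c\varphi)^{n-1-j}.
\]
The measure $dd^cv\wedge S=(dd^cu)^n-(dd^c\varphi)^n$ vanishes near
$K$, and it equals $(dd^cu)^n$ off $K$. Therefore
\begin{align*}
\int_U\chi_R\,(dd^cu)^n
&\leq\int_M\chi_R\,dd^cv\wedge S=\int_Mv\,dd^c\chi_R\wedge S\\
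&\leq\frac1R\sum_is_i\int_{B(x_i,1)}
\big(\omega+dd^c(R\chi_R)\big)\wedge S\\
&\leq\frac CR\sum_iV_i\,s_i(1+s_i)^{n-1}.
\end{align*}
The last step is Lemma \ref{cln} of the Appendix, together with
$\osc_{B(x_i,2)}u\leq4+s_i$. Letting $R\to\infty$ and using
(\ref{sum}), we get $\int_U(dd^cu)^n=0$, which is absurd.

By the inequality just proved and Montel's theorem, the unit ball of
$\HH_k$ for the norm $\max_K|f|$ is totally bounded. So $\HH_k$ is
finite dimensional.
\end{proof}

\begin{lemma}\label{jets}
There are $k_0,C>0$ with the following property. For every smooth psh
function $\eta$ on $M$ and every $\ell\in\{1,z_1,\dots,z_n\}$, there is
a holomorphic function $f$ on $M$ with $f-\ell=O(|z|^2)$ at $p$ and
\[
\int_M|f|^2e^{-k_0\varphi-\eta}\leq C\max_{K'}e^{-\eta}.
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff function supported in the interior of $K'$ and
equal to $1$ on $K$. For large $k_0$, independent of $\eta$, the weight
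\[
\Theta=k_0\psi+(n+1)\chi\log|z|^2+\eta
\]
satisfies $dd^c\Theta\geq dd^c\psi$ and $\Theta\leq k_0\varphi+\eta+C$.
Solve $\bar\partial v=\ell\,\bar\partial\chi$ by (\ref{horm}), and put
$f=\chi\ell-v$. Near $p$ the function $v$ is holomorphic and
$|v|^2|z|^{-2n-2}$ is integrable, so $v=O(|z|^2)$.
\end{proof}

Taking $\eta=0$, we get a holomorphic map
$F=(f_1,\dots,f_n):M\to\C^n$ with components in $\HH_{k_0}$ and with
$dF_p$ invertible. Its real Jacobian $\JJ=F^*\omega_0^n/\omega^n$ is a
constant multiple of $|df_1\wedge\dots\wedge df_n|^2$. By the
Poincar\'e--Lelong formula, $i\partial\bar\partial\log\JJ$ dominates
the Ricci form, so $\log\JJ$ is psh. By Proposition \ref{finite} and
(\ref{mv}),
\begin{equation}\label{dF}
|dF|^2\leq Ce^{k_0\varphi},\qquad\log\JJ\leq nk_0\varphi+C .
\end{equation}

\subsection{The heat flow for large times}
Let $\WW$ be the set of psh functions $w$ such that $e^w$ is continuous
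and $w\leq k\varphi+C$ for some $k,C>0$. It is closed under sums and
positive multiples. It contains $\log\JJ$, and it contains $\log|f|^2$
for every nonzero $f\in\HH_k$.

\begin{prop}\label{flat}
Let $w\in\WW$ with $w\leq k\varphi+C$. Then $P_tw$ is smooth, psh and
nondecreasing in $t$, and $P_tw\leq k\varphi+C_t$. Moreover
\[
P_tw-P_tw(p)\longrightarrow0\qquad\text{locally uniformly as }t\to\infty .
\]
\end{prop}

\begin{proof}
Theorem \ref{nitam} applies to $\max(w,-j)$. The functions
$P_t\max(w,-j)$ are therefore psh, hence nondecreasing in $t$, and so
they are not smaller than $w$. As $j\to\infty$ they decrease to
$P_tw\geq w$. Write $w=w^+-w^-$. At a point where $w$ is finite,
$P_tw^-$ is finite for all $t$. By (\ref{harnack}), applied to the
truncations, $P_tw^-$ is locally bounded on $M\times(0,\infty)$. Thus
$P_tw$ is a smooth solution of the heat equation, psh and nondecreasing
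in $t$. Its upper bound follows from (\ref{close}).

Let $t\geq1$ and $U^\pm=P_tw^\pm$. From now on the constants do not
depend on $t$. Since $w^+\leq C(1+r)$ and $P_tw(p)\geq P_1w(p)$, we
have $U^\pm(p,t)\leq C\sqrt t$. By (\ref{harnack}),
\[
U^\pm\leq C\sqrt t\quad\text{on }B(p,\sqrt t).
\]
The function $\partial_tP_tw=\Delta P_tw$ is a nonnegative solution of
the heat equation. So (\ref{harnack}) gives, on $B(p,\sqrt t)$,
\begin{equation}\label{lap}
0\leq\Delta P_tw\leq\frac Ct\int_{2t}^{3t}\partial_sP_sw(p)\,ds
\leq\frac C{\sqrt t}.
\end{equation}
The same argument applies to the psh function $w^+$. Hence
$\partial_tU^-\leq\partial_tU^+\leq C/\sqrt t$ on this ball, and
(\ref{liyau}) gives $|\nabla U^\pm|\leq C$ there.

Thus every sequence $t_j\to\infty$ has a subsequence along which
$P_tw-P_tw(p)$ converges locally uniformly to a Lipschitz psh function
vanishing at $p$. The limit is harmonic by (\ref{lap}), and so it is
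pluriharmonic. By Lemma \ref{strict} it is zero.
\end{proof}

The next proposition is the key step. It gives a single holomorphic
function that is integrable against the heat flow of every weight in
$\WW$.

\begin{prop}\label{universal}
There is a nonzero $f_0\in\HH_{k_0}$ such that for every $w\in\WW$ one
can find $t,k>0$ with
\begin{equation}\label{int}
\int_M|f_0|^2\,e^{-P_tw-k\varphi^+}<\infty .
\end{equation}
\end{prop}

\begin{proof}
For $w\in\WW$ let $I(w)$ be the set of elements of $\HH_{k_0}$ that
satisfy (\ref{int}) for some $t$ and $k$. The condition becomes weaker
as $t$ and $k$ grow, so $I(w)$ is a linear subspace. For $w'\in\WW$ we
have $P_tw'\leq k'\varphi^++C_t$, and therefore
\begin{equation}\label{nested}
I(w+w')\subset I(w)\cap I(w').
\end{equation}

We claim that $I(w)\neq0$. Say $w\leq k\varphi+C$, and let $V$ be the
vector space of holomorphic functions $f$ such that
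$\int|f|^2e^{-k_0\varphi-P_tw}<\infty$ for some $t$. Then
$V\subset\HH_{k_0+k}$. So $V$ is finite dimensional, and hence closed
under locally uniform convergence. Apply Lemma \ref{jets} with $\ell=1$
and $\eta=\eta_j=P_jw-P_jw(p)$, for $j=1,2,\dots$. By Proposition
\ref{flat}, $\eta_j\to0$ locally uniformly. We obtain $h_j\in V$ with
\[
h_j(p)=1,\qquad\int_M|h_j|^2e^{-k_0\varphi-\eta_j}\leq C .
\]
The $h_j$ are locally bounded in $L^2$, so a subsequence converges
locally uniformly to some $h\in V$ with $h(p)=1$. By Fatou's lemma
$h\in\HH_{k_0}$. Thus $h\in I(w)$, and the claim is proved.

Now choose $w_0\in\WW$ with $\dim I(w_0)$ minimal. By (\ref{nested}),
$I(w_0)=I(w_0+w)\subset I(w)$ for every $w\in\WW$. Any nonzero
$f_0\in I(w_0)$ has the required property.
\end{proof}

\subsection{Properness}

\begin{prop}\label{proper}
The function $\varphi$ is an exhaustion. Hence $\psi$ is a smooth
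strictly psh exhaustion with bounded gradient.
\end{prop}

\begin{proof}
With $c_0$ as in (\ref{lower}), apply Proposition \ref{universal} to
\[
w=\frac{2n-1}{c_0}\,\big(\log|f_0|^2+\log\JJ\big),
\]
and fix $t$ and $k$ such that (\ref{int}) holds. Fix also $A\in\R$. Let
$x$ be any point with $\varphi(x)\leq A$, and put
\[
B=B(x,\sqrt t),\qquad a=\av_B|f_0|^2>0,\qquad b=\av_B\JJ>0 .
\]
In what follows the constants do not depend on $x$. On $B(x,2\sqrt t)$
we have $\varphi^+\leq C$. Hence $|f_0|\leq C$ and $|dF|\leq C$ there,
by Proposition \ref{finite} and (\ref{dF}).

Let $u$ be either $\log|f_0|^2$ or $\log\JJ$. Then
$u\leq\Lambda:=C(1+\varphi^+)$ on $M$. By (\ref{lower}), (\ref{close})
and Jensen's inequality, at every point of $B$ we have
\[
P_tu=P_t\Lambda-P_t(\Lambda-u)\leq C-c_0\av_B(\Lambda-u)
\leq C+c_0\log\av_Be^u .
\]
So $e^{-P_tw}\geq C^{-1}(ab)^{1-2n}$ on $B$. Since $a\leq C$,
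\[
\int_B|f_0|^2e^{-P_tw-k\varphi^+}
\geq C^{-1}a^{2-2n}\,b^{1-2n}\Vol B\geq C^{-1}\,b^{1-2n}\Vol B .
\]
On the other hand, Lemma \ref{iso} of the Appendix and volume doubling
give $(b\Vol B)^{1-1/2n}\leq C\Vol B$, that is,
\[
\Vol B\geq C^{-1}b^{2n-1}.
\]
Thus every ball of radius $\sqrt t$ centered in $\{\varphi\leq A\}$
contributes at least a fixed positive amount to the finite integral
(\ref{int}). There cannot be infinitely many disjoint such balls. So
$\{\varphi\leq A\}$ is bounded, and hence compact.
\end{proof}

\section{Proof of Theorem \ref{main} by reduction to the irreducible
case}\label{secgen}

To pass to quotients we need the following fact. We write $G(M)$ for
the group of holomorphic isometries of $M$.

\begin{lemma}\label{compact}
If $M$ is as in Section \ref{secirr}, then $G(M)$ is compact.
\end{lemma}

\begin{proof}
Since $M$ is not flat and has nonnegative bisectional curvature, its
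scalar curvature $\kappa$ is positive at some point $q$. The group
$G(M)$ acts properly. If it is not compact, there are $g_j\in G(M)$
with $g_jq\to\infty$.

Let $w=\log\JJ$, $k=nk_0$, $L=k+1$ and $u=Q_Lw$. Then
$\Delta w\geq\kappa$, and $u\leq k\varphi+C$ by (\ref{dF}) and the
Lipschitz bound for $\varphi$. Put
\[
w_j=w\circ g_j-u(g_jq),\qquad u_j=u\circ g_j-u(g_jq)=Q_Lw_j .
\]
Along a subsequence, $u_j$ converges locally uniformly to a Lipschitz
psh function $u_\infty$ with $u_\infty(q)=0$.

Suppose first that $u_\infty$ is not constant. Then $P_tu_\infty$ is
strictly psh for some $t$, and $P_tu_j\to P_tu_\infty$ locally
uniformly. So $(dd^cP_tu)^n$ gives a definite mass to $B(g_jq,1)$ for
all large $j$, and its total mass is infinite. However,
$P_tu\leq k\varphi+C$ and $\varphi$ is an exhaustion. For every
constant $c$, the function $\max(P_tu+c,L\varphi)$ therefore equals
$L\varphi$ off a compact set. By Stokes' theorem its total
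Monge--Amp\`ere mass is $L^n\int_K(dd^c\varphi)^n$. For large $c$ it
equals $P_tu+c$ on any given ball. So $(dd^cP_tu)^n$ has finite mass, a
contradiction.

Suppose now that $u_\infty=0$. Since $u_j(q)=0$, there is $y_j$ with
$w_j(y_j)=L\,d(q,y_j)$. On a minimizing geodesic from $q$ to $y_j$ we
have $u_j\geq L\,d(q,\cdot)$, and hence $y_j\to q$. Choose
$\sigma,\varepsilon>0$ such that
$\varepsilon\Delta d(q,\cdot)^2\leq\kappa$ near $B(q,\sigma)$. The
functions $w_j-\varepsilon d(q,\cdot)^2$ are subharmonic there. They
are at least $-o(1)$ at $y_j$. Since $w_j\leq u_j$, they are at most
$-\varepsilon\sigma^2+o(1)$ on the boundary of the ball. This
contradicts the maximum principle.
\end{proof}

\subsection{Proof of (E), (S) and (D)}
Let $M$ be as in Theorem \ref{main}. By the de Rham theorem for
K\"ahler manifolds \cite{kn}, its universal cover is $\C^m\times Y$,
where $Y$ is a product of irreducible K\"ahler manifolds $Y_i$. Every
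isometry respects the splitting $\C^m\times Y$ and permutes the $Y_i$.
Each $G(Y_i)$ is compact, either because $Y_i$ is compact or by Lemma
\ref{compact}. So $G(Y)$ is compact.

Add up the functions given by Proposition \ref{proper} on the
noncompact factors $Y_i$, and average over $G(Y)$. We get a smooth
invariant psh exhaustion $\rho_Y$ of $Y$ with bounded gradient. It is
strictly psh if no $Y_i$ is compact.

Since $G(Y)$ is compact, the group $\Gamma$ of deck transformations
projects to a discrete group of isometries of $\C^m$. By Bieberbach's
theorem for such groups \cite[\S5.4]{ra}, the projection preserves a
real affine subspace $A$ and acts cocompactly on it. The function
\[
\rho(\zeta,y)=\sqrt{1+d(\zeta,A)^2}+\rho_Y(y)
\]
is smooth and $\Gamma$-invariant, and its gradient is bounded. It is
psh because the first term is convex. Its sublevel sets are compact
modulo $\Gamma$, so it descends to the required exhaustion of $M$.

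If $M$ is noncompact and the bisectional curvature is positive at one
point, the universal cover consists of a single noncompact irreducible
factor. Then $\rho$ is strictly psh. This proves (E), and (S) and (D)
follow by Section \ref{secmoser}.\qed

\subsection{Proof of (I)}
By Greene and Wu \cite{gw}, a complete noncompact manifold with
positive sectional curvature has a smooth Lipschitz exhaustion $\rho$
with positive definite Hessian. In particular $M$ is contractible. It
is irreducible, so $G=G(M)$ is compact by Lemma \ref{compact}, and we
may take $\rho$ to be $G$-invariant. Its only critical point $p$ is
fixed by $G$, and we normalize $\rho(p)=0$. By Cartan's linearization
theorem, there are holomorphic coordinates $z$ centered at $p$ in which
$G$ acts by unitary matrices.

On a small ball $\{|z|\leq\sigma\}$ the Hessian of $|z|^2$ is positive
definite. Choose $\delta,\varepsilon>0$ with
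$\varepsilon\sigma^2<\delta<\frac12\min_{|z|=\sigma}\rho$. Replace
$\rho$ by a regularized maximum of $\varepsilon|z|^2$ and $\rho-\delta$
on this ball, and by $\rho-\delta$ outside it. All the properties
listed above are preserved, and after rescaling $z$ we have
$\rho=|z|^2/4$ near $p$.

Choose a smooth convex function $h$ with $h(s)=s$ near $0$ and
$h''\geq h'$ for large $s$. The form $\omega'=dd^ch(\rho)$ is K\"ahler,
and $\omega'\geq h''(\rho)\,d\rho\wedge d^c\rho$. Hence a multiple of
$\rho$ is admissible for both $\omega$ and $\omega'$. By Theorem
\ref{moser}, the two forms are $G$-equivariantly symplectomorphic.

Let $Z$ be the gradient of $h(\rho)$ for the metric of $\omega'$. Then
$\mathcal L_Z\omega'=\omega'$. Moreover $d\rho(Z)>0$ away from $p$, and
$d\rho(Z)\leq h'/h''\leq1$ off a compact set. So the flow $Z^t$ is
complete, and $Z^{-t}(x)\to p$ as $t\to\infty$ for every $x$. Near $p$
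we have $\omega'=z^*\omega_0$, and $Z^{-t}$ is multiplication by
$e^{-t/2}$. Therefore
\[
\Phi(x)=e^{t/2}\,z\big(Z^{-t}(x)\big)
\]
is independent of $t$ for large $t$, and it defines a $G$-equivariant
diffeomorphism of $M$ onto $\C^n$. Finally
$\Phi^*\omega_0=e^t(Z^{-t})^*\omega'=\omega'$.\qed

\medskip

The same argument applies to $\rho=\sqrt{1+r^2}$ and the isotropy group
of $p$, when $M$ is complete and simply connected with nonpositive
sectional curvature. Thus McDuff's theorem and (I) both follow from
Theorem \ref{moser}.

\section{Appendix: two integral inequalities}

Here $M$ is complete with nonnegative bisectional curvature. The first
lemma is a Chern--Levine--Nirenberg inequality whose constant does not
depend on the local geometry.

\begin{lemma}\label{cln}
Let $u_1,\dots,u_n$ be continuous functions on $M$ with
$\omega+dd^cu_j\geq0$. Then
\[
\int_{B(x,1)}\bigwedge_{j=1}^n(\omega+dd^cu_j)
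\leq C(n)\Vol B(x,1)\prod_{j=1}^n\big(1+\osc_{B(x,2)}u_j\big).
\]
\end{lemma}

\begin{proof}
Let $1\leq a<b\leq2$ and $\chi=(b^2-d(x,\cdot)^2)^+$. By Lemma
\ref{env}(i), $4\omega+dd^c\chi\geq0$. Let $S$ be a product of $n-1$
currents, each equal to $\omega$ or to some $\omega+dd^cu_j$. Let $u$
be one of the $u_j$, normalized so that $-m\leq u\leq0$ on $B(x,2)$,
where $m=\osc_{B(x,2)}u$. Then
\begin{align*}
\int_M\chi\,dd^cu\wedge S
&=\int_{B(x,b)}u\,(4\omega+dd^c\chi)\wedge S-4\int_{B(x,b)}u\,\omega\wedge S\\
&\leq4m\int_{B(x,b)}\omega\wedge S .
\end{align*}
Since $\chi\leq4$, it follows that
\[
(b^2-a^2)\int_{B(x,a)}(\omega+dd^cu)\wedge S
\leq4(1+m)\int_{B(x,b)}\omega\wedge S .
\]
Apply this $n$ times, with the radii $1+j/n$, and use volume doubling.
\end{proof}

The second lemma is the Euclidean isoperimetric inequality for the
image of a ball, counted with multiplicity.

\begin{lemma}\label{iso}
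Let $F:M\to\C^n$ be holomorphic, with real Jacobian $\JJ$. If the
operator norm of $dF$ is at most $L$ on $B(x,2R)$, then
\[
\Big(\int_{B(x,R)}\JJ\Big)^{1-1/2n}
\leq C(n)\,L^{2n-1}R^{-1}\Vol B(x,2R).
\]
\end{lemma}

\begin{proof}
Take a smooth function $\chi\geq0$ supported in $B(x,2R)$, with
$\chi=1$ on $B(x,R)$ and $|d\chi|\leq2/R$. Let $\mu$ be the Euclidean
volume form and put
\[
N(\zeta)=\sum_{F(y)=\zeta}\chi(y).
\]
Since $F$ is holomorphic, $F^*\mu=\JJ\,d\mathrm{vol}$ with $\JJ\geq0$.
By the area formula, $N$ is integrable and
$\int\beta N\mu=\int\chi\,F^*(\beta\mu)$ for all bounded Borel
functions $\beta$. If $X$ is a compactly supported smooth vector field
on $\C^n$ with $|X|\leq1$, then
\[
\int_{\C^n}N\operatorname{div}X\,\mu
=-\int_Md\chi\wedge F^*(\iota_X\mu)
\leq2L^{2n-1}R^{-1}\Vol B(x,2R).
\]
So $N$ is a compactly supported function of bounded variation. By the
Sobolev inequality, its norm in $L^{2n/(2n-1)}$ is at most $C(n)$ times
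the last expression. As $N\geq1$ on $F(B(x,R))$, we conclude by noting
that
\[
\int_{B(x,R)}\JJ\leq\int_{\{N\geq1\}}N\mu\leq\int_{\C^n}N^{2n/(2n-1)}\mu .
\qedhere
\]
\end{proof}

\end{document}
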